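\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\Lap}{\mathcal{L}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gb}{\bar{\mathfrak{g}}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

\begin{document}
\title{Undecidability of the Rockland condition}
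\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that no algorithm decides whether a homogeneous left invariant differential operator on a Carnot group is hypoelliptic. This already holds for scalar operators of fixed order on a fixed group of step four, where the problem is equivalent to the halting problem. The proof adapts the enlargement of Carnot groups that Mohsen introduced for his index theorem.
\end{abstract}

\section*{Introduction}

Let $G$ be a Carnot group and $D$ a left invariant differential operator on $G$, homogeneous under the dilations. Since the work of Folland and Stein \cite{FS} and of Rothschild and Stein \cite{RS}, such operators have served as the local models of subelliptic analysis. Rockland \cite{Ro} conjectured that $D$ is hypoelliptic if and only if $\pi(D)$ is injective for every non-trivial irreducible unitary representation $\pi$ of $G$. This was proved by Beals \cite{Be} and by Helffer and Nourrigat \cite{HN}. The condition is the hypothesis of the index theorem of \cite{Mo}, it is the model for the characterisation of maximal hypoellipticity in \cite{AMY}, and it has recently entered geometric measure theory \cite{DGMV}.

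In each application the condition has to be verified. If $G$ is commutative, it says that a polynomial has no real zero on a sphere, and Tarski's algorithm \cite{Ta} decides this. On the Heisenberg group, Folland and Stein found that the sub-Laplacian plus $is$ times the central vector field is hypoelliptic unless $s$ belongs to one of two arithmetic progressions. Beyond such special families one argues case by case. This leaves a basic question: \emph{is there an algorithm which, given the coefficients of $D$, decides whether $D$ is hypoelliptic?} To our knowledge it had not been answered for any non-commutative group.

We show that the answer is no. In place of arithmetic progressions one can have the set of inputs on which a given program runs forever.

\begin{mainthm}\label{thmA}
There is a rational Carnot group $\bar G$, of rank $19$ and step $4$, with the following property. From any two counter machine one can compute a family $(D_s)_{s\in\R}$ of symmetric homogeneous left invariant scalar operators on $\bar G$, of one fixed degree and polynomial in $s$ with rational coefficients, such that $D_s$ fails to be hypoelliptic exactly when $s\in\N_0$ and the machine started with counters $(s,0)$ never halts.
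\end{mainthm}

\begin{mainthm}\label{thmB}
On every rational Carnot group, the set of rational homogeneous hypoelliptic operators is recursively enumerable. On $\bar G$, and on every free Carnot group of rank at least $19$ and step at least $4$, this set is complete. In particular it is undecidable.
\end{mainthm}

It also follows that the constant in the maximal hypoelliptic estimate has no computable bound (Corollary \ref{constants}). Our method leaves open the groups of step $2$ and $3$, and operators of order two.

The closest earlier results that we know are those of Adler \cite{Ad} and of Denef and Lipshitz \cite{DL}, who derive undecidability for solvability questions about differential equations from Hilbert's tenth problem, and the undecidability of the spectral gap of quantum spin systems \cite{CPW}. Two obstacles prevent a direct use of these ideas.
\begin{enumerate}
\item If $p$ is a polynomial and $N_1,\dots,N_n$ are the number operators, then $p(N_1,\dots,N_n)$ is injective exactly when $p$ has no zero in $\N_0^n$. But the Rockland condition on the Heisenberg group also requires the leading part of $p$ to have no non-zero root in $\R_+^n$. The zeros of $p$ then lie in a computable box.
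\item A machine can be run in Fock space, with its counters stored as the exponents of $z_1^{n_1}z_2^{n_2}$. To test whether $n_1=0$ we need to invert $N_1+1$, and this operator is not elliptic in the presence of a second variable.
\end{enumerate}

We get around them with the main idea of Mohsen's paper \cite{Mo}. He enlarges a Carnot group $G$ by an abelian normal subgroup $\g^*\oplus\R$ which acts on $L^2G$ by multiplication operators. The space $L^2G$ becomes an irreducible representation, and a central element separates it and its rescalings from the other representations. Two operators which agree modulo this central element can then differ only in these distinguished representations.

We realise Fock space inside $L^2(\C^2)$, as the kernel of two magnetic Cauchy--Riemann operators, and we enlarge the Lie algebra that these generate by multiplication operators. Where Mohsen adjoins coordinate functions, we also adjoin cubic polynomials which vanish on the two coordinate axes, and we give them degree one. For the resulting grading, the equation $(N_1+1)(N_2+1)f=g$ is part of an elliptic system. The program of the machine enters as a multiple of the central element, so it is seen only in the distinguished representation.

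Some other ingredients are classical. Weighted spaces of entire functions appear as magnetic zero modes in \cite{AC}, and the positivity used in Proposition \ref{elliptic} is a computation of contravariant symbols in the sense of Berezin \cite{Ber}. Storing a whole computation in one vector is an idea of Feynman \cite{Fe}. Our zero test is a weighted form of the identity $1-SS^*=P_0$ for the unilateral shift.

The paper has four sections and an appendix.
\begin{enumerate}
\item Section \ref{sec1} recalls the Rockland condition and reduces systems of equations to one operator.
\item Section \ref{sec2} constructs $\bar G$ and treats the representations in which the central element vanishes.
\item Section \ref{sec3} turns a machine into a system of differential equations on $\R^5$.
\item Section \ref{sec4} proves the two theorems.
\item Appendix \ref{app} contains the analysis behind recursive enumerability.
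\end{enumerate}

\section*{Notation}
\begin{itemize}
\item $\N_0=\{0,1,2,\dots\}$. For $n\in\N_0^2$ we put $|n|=n_1+n_2$ and $z^n=z_1^{n_1}z_2^{n_2}$.
\item Representations of groups are unitary. Elements of the enveloping algebra act on smooth vectors.
\item An operator or a polynomial is \emph{rational} if its coefficients lie in $\Q(i)$.
\item A recursively enumerable set is \emph{complete} if every recursively enumerable subset of $\N_0$ is its preimage under a computable map.
\end{itemize}

\section{Rockland condition for systems}\label{sec1}

\paragraph{Carnot groups.} By a Carnot group we mean a simply connected Lie group $G$ with a decomposition $\g=\g_1\oplus\dots\oplus\g_n$ such that $[\g_1,\g_k]=\g_{k+1}$ for all $k$, where $\g_n\neq0$ and $\g_{n+1}=0$. Its rank is $\dim\g_1$ and its step is $n$. It is \emph{rational} if we have fixed a homogeneous basis with structure constants in $\Q$. For $\lambda\in\R^*$, the automorphism $\alpha_\lambda$ multiplies $\g_k$ by $\lambda^k$.

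We view the complex enveloping algebra $\U(\g)$ as the algebra of left invariant differential operators. The space $\U_k(\g)$ of homogeneous operators of degree $k$ is spanned by the products of $k$ elements of $\g_1$. We write $D^*$ for the formal adjoint and $D^t$ for the transpose. We put $\Lap=-\sum_jX_j^2$, where $X_j$ is the fixed basis of $\g_1$.

\paragraph{The Rockland condition.} We use the following two theorems.

\begin{theorem}[\cite{Be,HN}]\label{rockland}
For $D\in\U_k(\g)$ with $k\geq1$, the following are equivalent.
\begin{enumerate}
\item $D$ is hypoelliptic.
\item $\pi(D)$ is injective on smooth vectors for every non-trivial irreducible representation $\pi$.
\item There is a constant $C$ such that $\norm{X_{j_1}\cdots X_{j_k}f}_{L^2}\leq C\norm{Df}_{L^2}$ for all $j_1,\dots,j_k$ and all $f\in\Sch(G)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{Di,Ki}]\label{dixmier}
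If $\pi$ is an irreducible representation of $G$, then $\pi(\U(\g))$ is a Weyl algebra or $\C$. In particular it is simple, with centre $\C$. The kernel of $\pi$ in $\U(\g)$ determines $\pi$ up to equivalence.
\end{theorem}

\begin{lem}\label{system}
Let $C_a\in\U_{k_a}(\g)$ be finitely many operators of positive degrees, and let $\nu=\max_ak_a$. The symmetric operator
$$D=\sum_aC_a^*\,\Lap^{\nu-k_a}\,C_a\in\U_{2\nu}(\g)$$
fails to be hypoelliptic if and only if some non-trivial irreducible representation has a non-zero smooth vector killed by all the $C_a$.
\end{lem}
\begin{proof}
Let $\pi$ be non-trivial and irreducible. A smooth vector killed by $\g_1$ is fixed by $G$, so it is zero. Hence $\pi(\Lap)$ is injective, and $\langle\pi(\Lap)^jw,w\rangle>0$ for all $j\geq0$ and all smooth $w\neq0$. Taking the inner product with $v$, we see that $\pi(D)v=0$ if and only if $\pi(C_a)v=0$ for all $a$. Now apply Theorem \ref{rockland}.
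\end{proof}

\section{Enlarging the group}\label{sec2}

\subsection{The construction of $\bar G$}

Let $\W$ be the algebra of differential operators with complex polynomial coefficients on $\R^5=\C^2\times\R$. We use coordinates $(z_1,z_2,y)$, and the index $j$ takes the values $1,2$. Put
$$q=z_1z_2,\qquad \phi=\tfrac14|z|^4,\qquad b_j=e^{-\phi}\partial_{\bar z_j}e^{\phi},\qquad d_j=e^{-\phi}\partial_{z_j}e^{\phi},\qquad c=\partial_y+y.$$
The $b_j$ commute with one another, with the $z_k$ and with the $d_k$. Moreover
\begin{equation}\label{basic}
d_j=|z|^2\bar z_j-b_j^*,\qquad [b_j,b_k^*]=\delta_{jk}|z|^2+z_j\bar z_k.
\end{equation}

\paragraph{The filtration.} Let $F_j=qz_j$ and $F_j'=q\bar z_j$. Let $\W_1$ be the span of the $19$ operators
$$1,\quad y,\quad \partial_y,\quad b_j,\quad b_j^*,\quad z_j,\quad \bar z_j,\quad F_j,\quad \bar F_j,\quad F_j',\quad \bar F_j'.$$
Let $\W_k$ be the span of the products of $k$ elements of $\W_1$, with $\W_0=\C$. These spaces increase, they are stable under adjoints, and their union is $\W$. For example $q\in\W_2$, but also $q^3=F_1F_2\in\W_2$.

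\paragraph{The group.} The skew-symmetric elements of $\W_1$ form a real space $\mathcal V$ of dimension $19$. Each of them is a constant real vector field plus $i$ times a real polynomial of degree at most $3$. Let $\tau$ be a central variable.

\begin{dfn}
The Lie algebra $\gb$ is the real Lie subalgebra of $\W[\tau]$ generated by $\tau\mathcal V$, graded by the powers of $\tau$. We write $\bar G$ for the corresponding simply connected group, and $Z$ for the central element $i\tau\in\gb_1$.
\end{dfn}

A bracket of length $k\geq2$ is $i\tau^k$ times a real polynomial of degree at most $4-k$. The third derivatives of $F_1$ do not all vanish. Hence $\bar G$ is a Carnot group of rank $19$ and step $4$. We choose a basis of $\gb$ made of operators with rational coefficients, which makes $\bar G$ rational. The multiplication operators in $\gb$ form an abelian ideal, which plays the part of $\g^*\oplus\R$ in \cite{Mo}.

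Setting $\tau=1$ gives a homomorphism $\rho:\U(\gb)\to\W$ with $\rho(\U_k(\gb))=\W_k$. It is the derivative of a representation of $\bar G$ on $L^2(\R^5)$, also denoted by $\rho$, in which each element acts by a translation followed by multiplication by $e^{iP}$, with $P$ a real polynomial.

A bounded operator commuting with $\rho$ commutes with multiplication by every character of $\R^5$, so it is multiplication by a function. This function is translation invariant. Hence $\rho$ is irreducible. Since $\rho(\U(\gb))=\W$, its space of smooth vectors is $\Sch(\R^5)$.

\paragraph{The other representations.} Consider the two-sided ideal
$$J=\bigoplus_k\big(\U_k(\gb)\cap\ker\rho\big).$$
The algebra $\U(\gb)$ is Noetherian and $\rho$ is defined over $\Q(i)$. So $J$ is generated as a left ideal by finitely many rational homogeneous elements $J_1,\dots,J_N$ of positive degree. We fix them once and for all.

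We call $\pi$ a \emph{boundary representation} if it is irreducible and non-trivial, with $\pi(J)=0$ and $\pi(Z)=0$.

\begin{prop}\label{dichotomy}
Let $\pi$ be a non-trivial irreducible representation of $\bar G$ which has a non-zero smooth vector killed by $J_1,\dots,J_N$. Then $\pi$ is a boundary representation, or it is equivalent to $\rho\circ\alpha_t$ for some $t\in\R^*$.
\end{prop}
\begin{proof}
The ideal $\pi(J)$ of the simple algebra $\pi(\U(\gb))$ kills a non-zero vector, so it is zero. We have $\pi(Z)=it$ with $t$ real, and there is nothing more to prove if $t=0$. Otherwise we compose $\pi$ with $\alpha_{1/t}$ and assume that $\pi(Z)=i$.

Let $D=\sum_{k\leq n}D_k$ lie in $\ker\rho$, where $D_k\in\U_k(\gb)$. Then $\sum_k(-iZ)^{n-k}D_k$ lies in $J$, and its image under $\pi$ is $\pi(D)$. Hence $\ker\rho\subseteq\ker\pi$. Since $\W$ is simple, the two kernels are equal, and Theorem \ref{dixmier} applies.
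\end{proof}

\subsection{Ellipticity at the boundary}

A \emph{lift of degree $k$} of $W\in\W_k$ is an element $\tilde W\in\U_k(\gb)$ with $\rho(\tilde W)=W$. It is unique modulo $J$. For a boundary representation $\pi$ we can therefore define $\sigma_k(W)=\pi(\tilde W)$. The maps $\sigma_k$ are linear, and
\begin{equation}\label{symbol}
\sigma_{k+k'}(WW')=\sigma_k(W)\sigma_{k'}(W'),\qquad \sigma_k(W^*)=\sigma_k(W)^*,\qquad \sigma_k(\W_{k-1})=0.
\end{equation}
The last identity holds because an element of $\W_{k-1}$ has a lift of degree $k$ divisible by $Z$.

Define the commuting operators $M_j=d_jz_j$, and let $A=M_1M_2$. The operator $M_j$ multiplies $z^ne^{-\phi}$ by $n_j+1$. The polynomials
$$\Phi=|q|^2|z|^2=|F_1|^2+|F_2|^2,\qquad \Psi=q^2|z|^2=F_1F_1'+F_2F_2'$$
belong to $\W_2$. We substitute \eqref{basic} in $M_j=d_jz_j$ and in $A=d_1d_2\,q$, and move the $b_j^*$ to the left. The only commutator that appears is $[\,|z|^2\bar z_1,b_2^*]=\bar q$. We obtain
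\begin{align}
M_j&=|z|^2|z_j|^2-b_j^*z_j,\label{eqM}\\
A&=|z|^2\Phi-|q|^2-b_1^*|z|^2F_2'-b_2^*|z|^2F_1'+b_1^*b_2^*q.\label{eqA}
\end{align}
Multiplication by $q^2$ on the right gives
\begin{align}
M_jq^2&=|z_j|^2\Psi-b_j^*F_jq,\label{eqMq}\\
Aq^2&=\Phi\Psi-F_1F_2\bar q-b_1^*\Psi F_2'-b_2^*\Psi F_1'+b_1^*b_2^*F_1F_2.\label{eqAq}
\end{align}
Every term on the right of these four formulas lies in $\W_4$.

\begin{prop}\label{elliptic}
Let $k,m\geq1$. Both $A^k$ and $q^{2k}A^k$ belong to $\W_{4k}$. In a boundary representation, no non-zero smooth vector is killed by all of
$$\sigma_1(b_1),\quad\sigma_1(b_2),\quad\sigma_1(c)^{m+1},\quad\sigma_{4k}(A^k),\quad\sigma_{4k}(q^{2k}A^k).$$
\end{prop}
\begin{proof}
For an integer $a$ put
$$Y_a=(M_1-a)(M_2-a)q^2=Aq^2-a(M_1+M_2)q^2+a^2q^2\in\W_4.$$
From $qM_j=(M_j-1)q$ we get
\begin{equation}\label{factor}
q^{2k}A^k=Y_{2k}Y_{2k-2}\cdots Y_2.
\end{equation}
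This proves the first assertion.

Fix a boundary representation $\pi$. The commutator of $z_j$ with an element of $\W_1$ is a constant. By \eqref{symbol}, $\sigma_1(z_j)$ is therefore central in $\pi(\U(\gb))$, so it is a scalar $\zeta_j$. Since $z_1^2z_2=F_1\in\W_1$, we have $\zeta_1^2\zeta_2=\sigma_3(F_1)=0$. Thus $\sigma_2(q)=\zeta_1\zeta_2=0$. There are two cases.

\emph{Case 1: $\zeta\neq0$.} Let $H_0$ be the space of smooth vectors killed by $\sigma_1(b_1)$ and $\sigma_1(b_2)$. It is stable under $\sigma_4(A)$, because $A$ commutes with the $b_j$. Since $\sigma_{4k}(A^k)=\sigma_4(A)^k$, it suffices to show that $\sigma_4(A)$ is injective on $H_0$.

For $v\in H_0$, the terms of \eqref{eqA} that begin with some $b_j^*$ do not contribute to $\langle\sigma_4(A)v,v\rangle$. Hence
$$\langle\sigma_4(A)v,v\rangle=|\zeta|^2\left(\norm{\sigma_1(\bar F_1)v}^2+\norm{\sigma_1(\bar F_2)v}^2\right).$$
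If $\sigma_4(A)v=0$, then $v$ is killed by the $\sigma_1(\bar F_j)$ and the $\sigma_1(b_j)$, and so by their commutators. We have $[b_2,\bar F_1]=\bar z_1^2$ and $[b_1,\bar F_2]=\bar z_2^2$. Therefore $\bar\zeta_1^2v=\bar\zeta_2^2v=0$, and $v=0$.

\emph{Case 2: $\zeta=0$.} The commutator of two elements of $\W_1$ is a constant plus a homogeneous quadratic polynomial in $z,\bar z$. So $\sigma_2$ vanishes on it. Hence $\pi$ is a character, and all the symbols are scalars.

Suppose that $\sigma_1(b_1)=\sigma_1(b_2)=\sigma_1(c)=0$. Then $\sigma_1$ vanishes on $1$, $y$, $\partial_y$, $b_j$, $b_j^*$, $z_j$ and $\bar z_j$. As $\pi$ is non-trivial, $\sigma_1$ is non-zero on one of the $F_j$ or $F_j'$. Since $|F_j|^2=|F_j'|^2$, it follows that $\sigma_2(\Phi)>0$. Since $|\Psi|^2=\Phi^2$, it follows that $\sigma_2(\Psi)\neq0$.

By \eqref{eqMq} and \eqref{eqAq}, we have $\sigma_4(Y_a)=\sigma_2(\Phi)\sigma_2(\Psi)\neq0$ for every $a$. By \eqref{factor}, the scalar $\sigma_{4k}(q^{2k}A^k)$ is non-zero.
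\end{proof}

\section{Counter machines}\label{sec3}

\paragraph{Machines.} A two counter machine has states $1,\dots,r$ and counters $n_1,n_2\in\N_0$. It starts in state $1$ and halts on reaching state $r$. Each state $p<r$ carries one instruction, of one of two kinds.
\begin{itemize}
\item \emph{Increment:} add $1$ to $n_j$ and go to $p'$.
\item \emph{Test:} if $n_j>0$, subtract $1$ from $n_j$ and go to $p'$; otherwise go to $p''$.
\end{itemize}

\begin{theorem}[Minsky {\cite[Chapter 14]{Mi}}]\label{minsky}
For every recursively enumerable set $S\subseteq\N_0$ there is a two counter machine which, started with counters $(2^x,0)$, halts if and only if $x\in S$.
\end{theorem}

\paragraph{The equations.} Fix a machine. We form a directed graph whose vertices are $0$, the states $1,\dots,r$, and two extra vertices $p^+,p^-$ for each test state $p$. We number the extra vertices $r+1,\dots,m$, and we put $l=3(m+1)$.

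The arrows are labelled by elements of $\W$. There is an arrow $0\to1$ with label $1$. An increment state gives an arrow $p\to p'$ with label $z_j$. A test state gives the five arrows
$$p\xrightarrow{\ d_j\ }p',\qquad p\xrightarrow{\ M_j^l\ }p^+\xrightarrow{\ M_j^l\ }p'',\qquad p\xrightarrow{\ M_j^{l-1}d_j\ }p^-\xrightarrow{\ -z_jM_j^l\ }p''.$$
Since $d_j\in\W_3$ and $M_j\in\W_4$, every label lies in $\W_{4l+1}$.

The vertices are stored in the variable $y$. For $0\leq\beta,\gamma\leq m$ let
$$e_{\gamma\beta}=\frac1{\beta!}\,y^\gamma\prod_{a=1}^m\Big(1-\frac{yc}{a}\Big)\,c^\beta\in\W_{4m}.$$
On functions $P(y)e^{-y^2/2}$, the operator $c$ differentiates $P$. Hence $e_{\gamma\beta}$ sends $y^\beta e^{-y^2/2}$ to $y^\gamma e^{-y^2/2}$, and it kills $y^{\beta'}e^{-y^2/2}$ for the other $\beta'\leq m$.

Let $T$ be the sum of the operators $B\,e_{\gamma\beta}$ over all arrows $\beta\to\gamma$, where $B$ is the label of the arrow. For $s\in\R$ put
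$$R_s=\tfrac14T+(s+1)^{2l}e_{00}\in\W_{4l+4m+1}.$$
We consider the equations
\begin{gather}
b_1u=b_2u=0,\qquad c^{m+1}u=0,\label{E1}\\
(M_1-s-1)e_{00}u=0,\qquad d_2e_{00}u=0,\label{E2}\\
(A^{2l}-R_s)u=0,\label{E3}\\
e_{rr}u=0.\label{E4}
\end{gather}

\begin{prop}\label{machine}
The equations \eqref{E1}--\eqref{E4} have a non-zero solution in $\Sch(\R^5)$ if and only if $s\in\N_0$ and the machine started with counters $(s,0)$ never halts.
\end{prop}
\begin{proof}
A smooth function satisfies \eqref{E1} if and only if it has the form
$$u=e^{-\phi-y^2/2}\sum_{\beta=0}^mf_\beta(z)\,y^\beta$$
with each $f_\beta$ entire. We work with the vector $f=(f_\beta)$. On it, $d_j$ acts as $\partial_{z_j}$ and the $e_{\gamma\beta}$ act as matrix units. The operator $A$ multiplies $z^n$ by
$$A(n)=(n_1+1)(n_2+1)\geq|n|+1.$$
In particular $A$ and the $M_j$ are invertible on power series.

The equations \eqref{E2} say that $f_0=\kappa z_1^s$ with $\kappa\in\C$ if $s\in\N_0$, and that $f_0=0$ otherwise. In both cases $A^{2l}f_0=(s+1)^{2l}f_0$. Let $f^0$ be the vector with $f_0$ in position $0$ and zero elsewhere. Then \eqref{E3} becomes
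\begin{equation}\label{fixed}
f=f^0+Kf,\qquad K=\tfrac14A^{-2l}T.
\end{equation}
No arrow ends at $0$, so the component $0$ of this equation is automatic.

\emph{Existence and uniqueness.} Let $\ell^1_w$ be the space of vectors of power series with finite norm $\sum_{\beta,n}|f_{\beta,n}|\,w(n)$, where $f_{\beta,n}$ are the Taylor coefficients. We use the two weights $w(n)=1$ and $w(n)=|n|!$.

Each label sends $z^n$ to $0$ or to a monomial $\theta z^{n'}$ with $|n'|\leq|n|+1$ and $|\theta|\leq A(n')^l$. For both weights,
$$\frac{|\theta|}{A(n')^{2l}}\cdot\frac{w(n')}{w(n)}\leq\frac{\max(1,|n'|)}{|n'|+1}\leq1.$$
At most three arrows leave each vertex. Hence $\norm{K}\leq\frac34$ on both spaces.

Every entire vector lies in the first space, so \eqref{fixed} has at most one entire solution. The vector $(1-K)^{-1}f^0$ lies in the second space, so it is entire and bounded by a multiple of $e^{|z|}$. By Cauchy's estimates its derivatives satisfy similar bounds, and the corresponding $u$ is a Schwartz function.

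Thus the Schwartz solutions of \eqref{E1}--\eqref{E3} form a line if $s\in\N_0$, and there is only the zero solution otherwise. It remains to take $s\in\N_0$ and $\kappa=1$, and to show that $f_r\neq0$ if and only if the machine halts.

\emph{The zero test.} Let $p$ test the counter $j$, and let $j'$ be the other index. By \eqref{fixed},
$$f_{p^+}=\tfrac14A^{-2l}M_j^lf_p,\qquad f_{p^-}=\tfrac14A^{-2l}M_j^{l-1}d_jf_p.$$
Together these two vertices contribute to $f_{p''}$ the term
\begin{align*}
&\tfrac1{16}A^{-2l}\left(M_j^lA^{-2l}M_j^l-z_jM_j^lA^{-2l}M_j^{l-1}d_j\right)f_p\\
&\qquad=\tfrac1{16}A^{-2l}M_{j'}^{-2l}\left(1-z_jM_j^{-1}d_j\right)f_p.
\end{align*}
The operator $1-z_jM_j^{-1}d_j$ fixes $z^n$ if $n_j=0$ and kills it if $n_j>0$. The remaining arrow from $p$ has label $d_j$, which kills $z^n$ exactly when $n_j=0$.

\emph{The run.} Identify the configuration with state $p$ and counters $n$ with the monomial $z^n$ in position $p$. After eliminating the vertices $0$ and $p^\pm$, the vector $g=(f_1,\dots,f_r)$ satisfies
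$$g=g^0+K'g.$$
Here $g^0$ is a positive multiple of the initial configuration. The operator $K'$ kills the configurations with state $r$. It sends every other configuration to its successor, multiplied by a number in $(0,\frac14]$.

Hence $g=\sum_{k\geq0}K'^kg^0$ in the unweighted space. This is a combination, with positive coefficients, of exactly the configurations that the machine visits. So $f_r\neq0$ if and only if it visits the state $r$.
\end{proof}

\section{Undecidability}\label{sec4}

\begin{proof}[Proof of Theorem \ref{thmA}]
We keep the notation of Section \ref{sec3}. Since $l=3(m+1)$, we have $8l=24m+24$ and
$$R_s\in\W_{16m+13},\qquad q^{4l}=(F_1F_2)^{4(m+1)}\in\W_{8m+8}.$$
Hence
\begin{equation}\label{lower}
R_s\in\W_{8l-1},\qquad q^{4l}R_s\in\W_{8l-1}.
\end{equation}
Consider the following homogeneous elements of $\U(\gb)$:
\begin{enumerate}
\item the generators $J_1,\dots,J_N$;
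\item lifts of $b_1$ and $b_2$ of degree $1$, and a lift of $c^{m+1}$ of degree $m+1$;
\item lifts of degree $8l$ of $A^{2l}-R_s$ and of $q^{4l}(A^{2l}-R_s)$;
\item lifts of degree $8l$ of $(M_1-s-1)e_{00}$, of $d_2e_{00}$ and of $e_{rr}$.
\end{enumerate}
The lifts in 3 exist by Proposition \ref{elliptic} and \eqref{lower}. We lift the coefficient of each power of $s$ separately. Rational lifts are found by linear algebra over $\Q(i)$, so the list can be computed from the machine. Let $D_s$ be the operator which Lemma \ref{system} associates with this list. It is polynomial in $s\in\R$, with rational coefficients.

Let $\pi$ be a non-trivial irreducible representation with a non-zero smooth vector killed by the whole list. If $\pi$ is a boundary representation, then by \eqref{symbol} and \eqref{lower} the elements in 3 act as $\sigma_{8l}(A^{2l})$ and $\sigma_{8l}(q^{4l}A^{2l})$. This contradicts Proposition \ref{elliptic} with $k=2l$. By Proposition \ref{dichotomy}, $\pi$ is therefore equivalent to some $\rho\circ\alpha_t$.

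In $\rho\circ\alpha_t$ the elements $J_a$ act by zero, and a lift of $W$ of degree $k$ acts by $t^kW$. The second equation in 3 follows from the first. So the vectors killed by the list are exactly the Schwartz solutions of \eqref{E1}--\eqref{E4}. The theorem now follows from Lemma \ref{system} and Proposition \ref{machine}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The first assertion is Theorem \ref{re} in the appendix. Let $S\subseteq\N_0$ be recursively enumerable, and apply Theorem \ref{thmA} to the machine given by Theorem \ref{minsky}. Then $x\in S$ if and only if $D_{2^x}$ is hypoelliptic. This proves completeness for $\bar G$.

A free Carnot Lie algebra $\g$ of rank at least $19$ and step at least $4$ has a rational graded surjection onto $\gb$. Lift the elements of the above list to $\U(\g)$, preserving degrees, and add a rational homogeneous basis of the kernel of $\g\to\gb$. This kernel generates a two-sided ideal of $\U(\g)$, and it generates it already as a left ideal. As in Proposition \ref{dichotomy}, an irreducible representation with a non-zero smooth vector killed by the new list thus factors through $\bar G$. So Lemma \ref{system} gives a family with the same exceptional values of $s$.
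\end{proof}

Fix a machine whose set of halting inputs is not recursive, and let $D_s$ be its family. When $D_s$ is hypoelliptic, let $C(s)$ be the smallest constant in part 3 of Theorem \ref{rockland}.

\begin{cor}\label{constants}
There is no computable function $\Gamma:\N_0\to\N_0$ such that $C(s)\leq\Gamma(s)$ for every $s\in\N_0$ for which $D_s$ is hypoelliptic.
\end{cor}
\begin{proof}
Suppose that $\Gamma$ exists. Let $\mathcal E\subseteq\Sch(\bar G)$ be the countable dense set described in the appendix. By Theorem \ref{rockland}, $D_s$ fails to be hypoelliptic if and only if the estimate with constant $\Gamma(s)$ fails for some $f\in\mathcal E$. For given $f$ and $s$ this is an inequality between computable rational numbers. The non-halting inputs would then be recursively enumerable, and the halting inputs would form a recursive set.
\end{proof}

\begin{rem}
The operators $D_s$ are symmetric, so the Rockland condition holds for $D_s$ exactly when it holds for its adjoint. The group $\bar G$ has a lattice, and the $D_s$ descend to the compact quotient with principal symbol $D_s$ at every point. Hence the hypothesis of the index theorem of \cite{Mo} is undecidable on one fixed closed manifold. Likewise, by part 3 of Theorem \ref{rockland}, maximal hypoellipticity is undecidable for polynomials in one fixed system of H\"ormander vector fields.
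\end{rem}

\begin{rem}
We do not know whether hypoellipticity is decidable on the Heisenberg groups. The order of our operators is fixed once the machine is fixed, but it is large.
\end{rem}

\appendix
\section{Recognising hypoelliptic operators}\label{app}

Let $G$ be a rational Carnot group, identified with $\g$ by exponential coordinates. Let $|g|$ be the Euclidean norm in these coordinates, and normalise the Haar measure by $\int e^{-|g|^2}dg=1$.

Let $\mathcal E$ be the set of functions $P(g)e^{-|g|^2/2}$ with $P$ a rational polynomial. It is dense in $\Sch(G)$, and rational operators act on it in a computable way. Let $\delta(g)$ be the Carnot--Carath\'eodory distance from $g$ to the identity. Fix an integer $L$ so large that the norm
$$\norm{f}_*^2=\int(1+|g|^2)^L\Big(|f|^2+\sum_j|X_jf|^2\Big)dg$$
dominates a multiple of $\norm{\delta f}_{L^1}+\sum_j\norm{X_jf}_{L^1}$. For $f\in\mathcal E$, both $\norm{f}_{L^2}^2$ and $\norm{f}_*^2$ are computable rational numbers.

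We use two further results, for which see also \cite{FR}.
\begin{itemize}
\item (Hulanicki \cite{Hu}) If $\psi\in C_c^\infty(\R)$, then $\psi(\Lap)$ is convolution by a Schwartz function $h$. One has $\pi(h)=\psi(\pi(\Lap))$ in every representation $\pi$.
\item (Geller \cite{Ge}) If a homogeneous left invariant operator and its transpose are hypoelliptic, then every tempered distribution in its kernel is a polynomial.
\end{itemize}

Choose a real $\psi\in C_c^\infty((0,\infty))$ with $\int_0^\infty\psi(t^2)^2\,dt/t=1$, and let $h$ be its kernel. For every $k$, the function $h$ is $\Lap^k$ applied to a Schwartz function. Hence $h$ is orthogonal to all polynomials. Let $h_t$ be the dilate of $h$ with the same $L^1$ norm for which $\pi(h_t)=(\pi\circ\alpha_t)(h)=\psi(t^2\pi(\Lap))$.

\begin{prop}\label{gap}
There is $\epsilon>0$, depending only on $G$ and on the choices above, with the following property. If $D$ is homogeneous of positive degree, then
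$$\inf_{f\in\Sch(G)}\norm{h-D^tf}_*$$
is zero if $D$ is hypoelliptic, and is at least $\epsilon$ otherwise.
\end{prop}
\begin{proof}
Suppose that $D$ is hypoelliptic. By Theorem \ref{rockland} so is $D^*D$, and so is its transpose, which is its complex conjugate. A linear form which is continuous for $\norm{\cdot}_*$ and vanishes on $D^t\Sch(G)$ is a tempered distribution $w$ with $Dw=0$. By Geller's theorem for $D^*D$, it is a polynomial, so it vanishes on $h$. The Hahn--Banach theorem shows that the infimum is zero.

For the other case, let $k\in\Sch(G)$ have integral zero. Then
\begin{equation}\label{almost}
\norm{k\star h_t}_{L^1}\leq C\min(t,t^{-1})\norm{k}_*.
\end{equation}
For $t\leq1$ this follows from $\int h=0$ and $\norm{k(\cdot\,g^{-1})-k}_{L^1}\leq\delta(g)\sum_j\norm{X_jk}_{L^1}$. For $t\geq1$ it follows from $\int k=0$ and $\norm{h_t(g^{-1}\cdot)-h_t}_{L^1}\leq C'\delta(g)/t$.

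Let $\pi$ be non-trivial and irreducible, and let $v\neq0$ be a smooth vector. Since $\pi(\Lap)$ is injective, the spectral theorem gives $v=\int_0^\infty\pi(h_t)^2v\,dt/t$. Thus the finite number
$$\mu=\sup_{t>0}\norm{\pi(h_t)v}$$
is positive. By \eqref{almost}, $\norm{\pi(k)v}\leq2C\norm{k}_*\mu$. The number $\mu$ does not change when $\pi$ is replaced by $\pi\circ\alpha_t$, so
\begin{equation}\label{besov}
\sup_{t>0}\norm{(\pi\circ\alpha_t)(k)v}\leq2C\norm{k}_*\,\mu.
\end{equation}

If $D$ is not hypoelliptic, choose $\pi$ and $v$ with $\pi(D)v=0$. Take $k=h-D^tf$, which has integral zero. We have
$$(\pi\circ\alpha_t)(D^tf)v=(\pi\circ\alpha_t)(f)\,(\pi\circ\alpha_t)(D)v=0.$$
So the left side of \eqref{besov} equals $\mu$, and $\norm{k}_*\geq1/(2C)$.
\end{proof}

\begin{theorem}\label{re}
The set of rational homogeneous hypoelliptic operators on $G$ is recursively enumerable.
\end{theorem}
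\begin{proof}
The case of degree zero is trivial. Fix $\eta\in\Q$ with $0<3\eta\leq\epsilon$, and fix $h'\in\mathcal E$ with $\norm{h-h'}_*<\eta$. These are finite data which do not depend on $D$. By Proposition \ref{gap} and the density of $\mathcal E$, an operator $D$ of positive degree is hypoelliptic if and only if $\norm{h'-D^tf}_*<2\eta$ for some $f\in\mathcal E$. This inequality is decidable for each pair $(D,f)$.
\end{proof}

\end{document}
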